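# A Briançon–Skoda theorem with denominators, and uniform symbolic topologies in all excellent normal domains

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $R$ be an excellent normal domain of finite Krull dimension, of any characteristic. We prove that there is an integer $h$ such that $\overline{I^{hn}}:J^n\subseteq (I:J)^n$ for all ideals $I,J$ and all $n\ge1$. In particular $I^{(hn)}\subseteq I^n$ for all $I$ and $n$. This solves the uniform symbolic topology problem of Huneke, Katz and Validashti for normal rings, with no further condition on the singularities. We also obtain a uniform Izumi inequality, determine which affine varieties over an algebraically closed field have uniform symbolic topologies, and show that the property fails for a non-normal complete local domain of dimension two.

## 1. Introduction

The Briançon–Skoda theorem turns a size estimate into ideal membership: in a regular ring, $\overline{I^{r+n-1}}\subseteq I^n$ if $I$ has $r$ generators. See [BS], and [Sz] for an elementary analytic proof. On singular spaces one asks for versions of such statements whose constants depend on the space but not on the ideal. For the Briançon–Skoda theorem itself this was achieved by Huneke [Hu] for large classes of rings. It was extended to all reduced quasi-excellent rings of finite dimension by Ma, McDonald, R.G. and Schwede [MMRS].

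The companion problem, in which the size estimate is replaced by an order of vanishing, has remained open. Write
$$I^{(n)}=\bigcap_{P\in\operatorname{Ass}(R/I)}(I^nR_P\cap R).$$
Huneke, Katz and Validashti [HKV1, HKV2] asked when there is a single $h$ such that $P^{(hn)}\subseteq P^n$ for all primes $P$ and all $n$. This is the *uniform symbolic topology property*. They asked in particular whether complete local domains have it [HKV2, Question 1.1].

### Previous results

Swanson [Sw] obtained an $h$ depending on $P$ whenever the symbolic and adic topologies of $P$ agree. A uniform $h$ was known in the following principal cases.

* Regular rings of finite dimension, by Ein–Lazarsfeld–Smith [ELS], Hochster–Huneke [HH3], Ma–Schwede [MS] and Murayama [Mu].
* A large class of equicharacteristic isolated singularities [HKV1].
* Under mild conditions, equicharacteristic normal domains that are finite abelian extensions of regular domains [HK1].
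* Diagonally $F$-regular algebras [CS], and then all $F$-finite strongly $F$-regular domains [Po2].
* Local rings of klt type over $\mathbb C$, by Luo and Polstra [LP], who also give effective constants in this case and in the strongly $F$-regular case.

For general normal singularities the problem was open even for primes of dimension one; see [HK2].

### New results

An excellent domain is *geometrically unibranch* if its normalization map is a universal homeomorphism. Normal domains have this property.

**Theorem A.** *Let $R$ be an excellent domain of finite Krull dimension that is normal, or more generally geometrically unibranch. There is an integer $h$ such that*
$$\overline{I^{hn}}:J^n\ \subseteq\ (I:J)^n$$
*for all ideals $I,J\subseteq R$ and all $n\ge1$.*

On a germ of a normal complex space, this says that an estimate $|\phi|\,|J|^n\le C|I|^{hn}$ implies $\phi\in(I:J)^n$.

If $f\in I^{(hn)}$, prime avoidance gives an element $w$ with $wf\in I^{hn}$ and $I:w=I$. Taking $J=(w)$ gives our main application.

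**Theorem B.** *For $R$ and $h$ as in Theorem A, we have $I^{(hn)}\subseteq I^n$ for every ideal $I$ and every $n\ge1$.*

This covers all normal affine varieties over any field, all normal domains of finite type over $\mathbb Z$, all normal analytic local rings, and all complete normal local domains, including those of mixed characteristic. The constant $h$ is not effective.

For $x\ne0$ let $\operatorname{ord}_P(x)=\max\{n:x\in P^nR_P\}$.

**Theorem C.** *Let $R$ be an excellent normal domain of finite dimension. There is a constant $C$ such that, for all primes $P,Q$:*

1. *if $P\subseteq Q^{(t)}$, then $P^{(Cn)}\subseteq Q^{(tn)}$ for all $n$;*
2. *$\operatorname{ord}_P(xy)\le C(\operatorname{ord}_Px+\operatorname{ord}_Py)$ for all nonzero $x,y\in R$.*

Uniform Zariski–Nagata and Izumi theorems of this kind were proved by Polstra [Po1] for normal domains essentially of finite type over a field.

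The hypothesis on branches cannot be dropped.

**Theorem D.**

1. *Let $R$ be a finitely generated domain of dimension at least $2$ over an algebraically closed field. Then $R$ has the uniform symbolic topology property if and only if its normalization map is bijective on closed points.*
2. *There is a two-dimensional complete local domain in which the symbolic and adic topologies of every prime agree, but no $n$ satisfies $P^{(n)}\subseteq P^2$ for all primes $P$.*

Thus [HKV2, Question 1.1] has a positive answer for normal rings and a negative answer in general.

### Method

In §3 we prove the containment up to a fixed multiplier. We adapt Murayama's argument for regular rings [Mu], which extracts an $n$-th root and applies the Briançon–Skoda theorem in a big Cohen–Macaulay algebra. Such multipliers go back to [HH3]. By the bootstrapping idea of [HKV1, HK2], it then suffices to prove a uniform statement with no control on its rate (Proposition 5).

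The new part is the proof of that statement. We take an ultraproduct $R^*$ of counterexamples and pass to a regular chart $A$ of an alteration. Results about regular rings give information only in an ultrapower of $A$, which is too large for descent to $R^*$. Applying the multiplier theorem to the *singular cone over $A$* gives division formulas of bounded degree (§4). These hold in $A\otimes_RR^*$. From that ring we descend by a non-Noetherian version of Zariski's subspace theorem (§5), and this is where normality is used.

## 2. Results used

We use standard facts on integral closure [SH]. In particular, if $d\ge1$, every ideal in a Noetherian local ring of dimension at most $d$ with infinite residue field has a reduction generated by $d$ elements. We also use the following five theorems.

**(E1) Uniform Briançon–Skoda and Artin–Rees** [Hu; MMRS]. Let $S$ be an excellent domain of finite dimension. There is $b$ with $\overline{I^{n+b}}\subseteq I^n$ for all ideals $I$ and all $n\ge0$. For each ideal $Q$ there is $\ell$ with $I^{n+\ell}\cap Q\subseteq I^nQ$ for all $I$ and $n$. The same constants work in all localizations of $S$.

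**(E2) Big Cohen–Macaulay algebras.** Let $D$ be a complete Noetherian local domain, $\mathfrak q$ an ideal with $r$ generators, and $m\ge1$. There is a $D$-algebra $B$ on which every system of parameters is a regular sequence, such that $\overline{\mathfrak q^{\,r+m-1}}\subseteq\mathfrak q^mB$. See [HH1] and [HH2, Theorem 7.1] in characteristic $p$, [AS, §7] in equal characteristic zero, and [Bh] and [RS, Corollary 5.1] in mixed characteristic. See also [Mu, Part I].

**(E3) Weak local uniformization** (Gabber) [ILO, Exposé VII, Theorem 1.1]. For an excellent domain $R$ there are finitely many regular domains $A\supseteq R$, of finite type over $R$, whose spectra cover $\operatorname{Spec}R$ in the alteration topology.

Such a cover is refined by a Zariski cover of a proper surjective $R$-scheme [ILO, Exposé II]. By the valuative criterion of properness, every valuation ring $V\supseteq R$ is therefore dominated by a valuation ring $W$ that receives an $R$-algebra map from one of these $A$.

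**(E4) Strong generation** [Ao]. For an excellent ring $S$ of finite dimension there are $G\in D^b(\operatorname{mod}S)$ and an integer $r$ such that every object of $D^b(\operatorname{mod}S)$ is obtained from finite sums of shifts of $G$ using direct summands and at most $r$ cones.

**(E5) Dualizing complexes** [Ly, Theorem 6.5]. An excellent ring of finite dimension has a faithfully flat étale extension that admits a dualizing complex.

For rings essentially of finite type over a field, over $\mathbb Z$, or over a complete local ring, (E5) is unnecessary and (E1) is already in [Hu].

Call a domain **good** if it is excellent and has a dualizing complex. A good domain has finite dimension, and any domain essentially of finite type over it is good. Complexes are indexed cohomologically, and $P^{\ge j}$, $P^{\le j}$ denote brutal truncations. We write $S(X)$ for the localization of $S[X]$ at the polynomials whose coefficients generate the unit ideal.

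## 3. The containment up to a multiplier

The passage from strong generation to uniform annihilators follows an idea of Iyengar and Takahashi [IT].

**Lemma 1.** *Let $S$ be a good domain and $c\neq0$ an element with $S_c$ regular. There is $e\ge1$ such that*
$$c^e\operatorname{Tor}^{S_\mathfrak p}_{\delta+1}(M,N)=0,\qquad \delta=\operatorname{ht}\mathfrak p,$$
*for every prime $\mathfrak p$, every finite $S_\mathfrak p$-module $M$ and every $S_\mathfrak p$-module $N$.*

*Proof.* Take $G$ as in (E4), and a resolution $F$ of $G$ by finite free modules. For large $j$ there is a triangle $F^{\ge-j}\to G\to Z[j+1]$ with $Z$ a module. Since $S_c$ has finite global dimension, the second arrow vanishes after inverting $c$ if $j$ is large enough. So a power of $c$ kills that arrow, and hence kills the identity of $G$ in the Verdier quotient $D^b(\operatorname{mod}S)/\operatorname{Perf}(S)$.

If $x$ and $y$ kill two vertices of a triangle, then $xy$ kills the third. By (E4), a single power $c^\alpha$ therefore kills every object of the quotient. This means that multiplication by $c^\alpha$ on any finite $S$-module factors through a perfect complex. Localizing, we obtain a factorization
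$$c^\alpha:\ M\xrightarrow{\ u\ }P\longrightarrow M$$
in the derived category of $S_\mathfrak p$, with $P$ a bounded complex of finite free modules.

Let $\omega$ be a dualizing complex of $S$, shifted so that its generic stalk lies in degree $0$. Then $\omega_\mathfrak p$ is represented by a complex of injectives in degrees $0,\dots,\delta$. Also $\omega_c$ is an invertible $S_c$-module, so $S_c$ is a direct summand of some $\omega_c^{\oplus s}$. Clearing denominators gives maps $S\to\omega^{\oplus s}\to S$ with composite $c^\beta$, where $\beta$ is independent of $\mathfrak p$ and $M$.

Consequently, multiplication by $c^\beta$ on $P^{\le-\delta-1}$ factors through $P^{\le-\delta-1}\otimes\omega_\mathfrak p^{\oplus s}$. This is a bounded complex of injectives in degrees $\le-1$, so it receives no nonzero map from $M$. The triangle $P^{\ge-\delta}\to P\to P^{\le-\delta-1}$ now shows that $c^\beta u$ lifts to $P^{\ge-\delta}$.

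Thus multiplication by $c^{\alpha+\beta}$ on $M$ factors through $P^{\ge-\delta}$. Since $H^{-\delta-1}(P^{\ge-\delta}\otimes N)=0$, any positive $e\ge\alpha+\beta$ works. ∎

**Proposition 2.** *Let $S,c,e$ be as in Lemma 1, and let $d\ge\max(1,\dim S)$. For all ideals $I,J$ and all $m,n\ge1$,*
$$c^{en}\big(\overline{I^{(m+d)n}}:J^n\big)\ \subseteq\ \overline{(I^m:J)^n}.$$

The ring $S$ need not be normal here. We will use this in §4.

*Proof.* Put $L=I^m:J$, and suppose $fJ^n\subseteq\overline{I^{(m+d)n}}$. Integral dependence can be tested locally, after a faithfully flat extension, and modulo minimal primes. So it suffices to show that $c^{en}f\in\overline{L^nD}$ whenever $\mathfrak p$ is a prime and $D$ is the quotient of the completion of $S_\mathfrak p(X)$ by a minimal prime. By excellence, $\dim D=\delta:=\operatorname{ht}\mathfrak p$.

Let $D'=D[g]$, where $g$ is an $n$-th root of $f$ in an algebraic closure of the fraction field of $D$. This is a complete local domain of dimension $\delta$ with infinite residue field. For $w\in J$ we have $(wg)^n\in\overline{I^{(m+d)n}D'}$, and hence $wg\in\overline{I^{m+d}D'}$. Apply (E2) to a $d$-generated reduction of $ID'$. We obtain a big Cohen–Macaulay $D'$-algebra $B$ with
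$$Jg\subseteq I^mB. \tag{1}$$

A system of parameters of $S_\mathfrak p$ is also one of $D'$. Hence $R\Gamma_\mathfrak p(B)=H[-\delta]$, where $H=H^\delta_\mathfrak p(B)\ne0$. If $M$ is an $S_\mathfrak p$-module of finite length, then $M\otimes^LB\simeq M\otimes^LR\Gamma_\mathfrak p(B)$. Lemma 1 gives
$$c^e\operatorname{Tor}^{S_\mathfrak p}_1(M,B)\cong c^e\operatorname{Tor}^{S_\mathfrak p}_{\delta+1}(M,H)=0. \tag{2}$$

Write $J=(w_1,\dots,w_s)$. In $S_\mathfrak p$, put $I_t=I^m+\mathfrak p^t$ and $L_t=I_t:J$. Multiplication by the $w_j$ gives an exact sequence of modules of finite length
$$0\to S_\mathfrak p/L_t\to(S_\mathfrak p/I_t)^s\to M_t\to0.$$
Tensor it with $B$. By (1), the class of $g$ in $B/L_tB$ comes from $\operatorname{Tor}_1(M_t,B)$. By (2), $c^eg\in L_tB$.

The ordinary Artin–Rees lemma for $S_\mathfrak p/LS_\mathfrak p\subseteq(S_\mathfrak p/I^mS_\mathfrak p)^s$ gives $L_t\subseteq(L+\mathfrak p^{t-t_0})S_\mathfrak p$ for some $t_0$ and all $t\ge t_0$. Thus $u=c^{en}f=(c^eg)^n$ satisfies
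$$u^j\in(L^{nj}+\mathfrak p^t)B\qquad\text{for all }j,t.$$

Since $D$ is a complete local domain and $H^{\dim D}_\mathfrak p(B)\ne0$, there is a nonzero $D$-linear map $\varphi:B\to D$ [Ho, Corollary 2.4]. After precomposing with multiplication by an element of $B$, we may assume $\varphi(1)\ne0$. Applying $\varphi$ and Krull's intersection theorem gives $\varphi(1)u^j\in L^{nj}D$ for all $j$. Hence $u\in\overline{L^nD}$. ∎

## 4. Division with bounded degrees on a regular chart

Let $R$ be a good domain all of whose residue fields are infinite. Let $A=R[x_1,\dots,x_s]$ be a regular domain containing $R$. Write $A_{\le j}$ for the $R$-submodule spanned by the monomials of degree at most $j$ in $x_1,\dots,x_s$.

**Proposition 3.** *There are integers $q,r$ and a function $N:\mathbb N\to\mathbb N$ with the following property. For every prime $\mathfrak p\subset R$, ideal $I\subseteq R$ and element $w\in R$, there are $a_1,\dots,a_r\in A_{\le q}$ such that:*

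1. *$wa_\lambda\in IA_{\le q}$ for all $\lambda$;*
2. *for every $n\ge1$, each $f\in R$ with $wf\in I^{N(n)}$ can be written as*
$$f=\sum_{|\alpha|=n}y_\alpha\, a_1^{\alpha_1}\cdots a_r^{\alpha_r},\qquad y_\alpha\in A_{\le N(n)}\otimes_RR_\mathfrak p.$$

*Proof.* Consider the graded domain
$$S=R[t,x_1t,\dots,x_st]=\bigoplus_{j\ge0}A_{\le j}\,t^j\subseteq A[t].$$
It is good, and $S_t=A[t,t^{-1}]$ is regular. Let $d=\dim S$, let $b$ be the constant of (E1) for $S$, and let $e$ be given by Lemma 1 for $c=t$. Set
$$q=2e,\qquad r=d(q+1),\qquad N(n)=2(n+b)\max(e,d+1).$$

Given $\mathfrak p,I,w$, consider the homogeneous ideal $\mathfrak c=IS:_Sw$ and the prime $\mathfrak N=\mathfrak p\oplus S_{>0}$. Choose $z_1,\dots,z_d\in\mathfrak c$ generating a reduction of $\mathfrak cS_\mathfrak N$, and write $z_i=\sum_ja_{ij}t^j$. Let $a_1,\dots,a_r$ be the coefficients $a_{ij}$ with $j\le q$. Since $\mathfrak c$ is homogeneous, $wa_{ij}\in IA_{\le j}$. This proves the first assertion.

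Let $\mathfrak d\subseteq S$ be the ideal generated by the elements $a_{ij}t^j$ with $j\le q$. Then $(z_1,\dots,z_d)\subseteq\mathfrak d+S_{>2e}$.

Suppose $wf\in I^{N(n)}$, and put $\nu=2(n+b)$. Then $w^\nu f\in I^{(1+d)\nu}$. Proposition 2 with $m=1$ gives $t^{e\nu}f\in\overline{\mathfrak c^\nu}$. By (E1), in $S_\mathfrak N$ we have
$$t^{e\nu}f\in(z_1,\dots,z_d)^{2n+b}\subseteq\mathfrak d^n+(S_{>2e})^{n+b}\subseteq\mathfrak d^n+S_{>e\nu}.$$
Every element of $S\setminus\mathfrak N$ is already a unit in $(S/S_{>e\nu})\otimes_RR_\mathfrak p$, being a unit plus a nilpotent. So $t^{e\nu}f\in\mathfrak d^n+S_{>e\nu}$ holds in the graded ring $S\otimes_RR_\mathfrak p$. Take the component of degree $e\nu$ and set $t=1$. Since $e\nu\le N(n)$, this proves the second assertion. ∎

## 5. A subspace theorem after a non-Noetherian base change

For $\Lambda=S$ the next proposition amounts to Krull's intersection theorem. In general its proof uses the stronger fact, Zariski's subspace theorem, that the topology of a normal local ring is induced from any local ring of finite type dominating it. We prove the form that we need.

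**Proposition 4.** *Let $(S,\mathfrak m)$ be an excellent normal local domain, and let $A$ be a torsion-free $S$-algebra of finite type. Let $S\to(\Lambda,\mathfrak M)$ be a flat local homomorphism, with $\Lambda$ not necessarily Noetherian. Let $\mathfrak a\subseteq\Lambda$ be an ideal with $\sqrt{\mathfrak a}=\mathfrak M$, such that for some $\ell$*
$$\mathfrak a^{n+\ell}\cap\mathfrak m\Lambda\subseteq\mathfrak m\mathfrak a^n\qquad\text{for all }n. \tag{3}$$
*Let $\mathfrak b\subseteq A\otimes_S\Lambda$ be a finitely generated ideal such that $\mathfrak b$ and $\mathfrak M$ together do not generate the unit ideal. If $f\in\Lambda$ and $1\otimes f\in\bigcap_n\mathfrak b^n$, then $f\in\bigcap_n\mathfrak a^n$.*

*Proof.* Put $\kappa_0=S/\mathfrak m$, $\kappa=\Lambda/\mathfrak M$ and $\Lambda_n=\Lambda/\mathfrak a^n$.

**Step 1: a field of definition.** Choose a maximal ideal $\mathfrak y$ of $A\otimes_S\kappa$ containing the image of $\mathfrak b$. A finite set of generators of $\mathfrak y$ is defined over a finitely generated extension $\kappa_1\subseteq\kappa$ of $\kappa_0$. Let $X=(X_1,\dots,X_s)$ be a transcendence basis of $\kappa_1/\kappa_0$, and let $\kappa'$ be the separable closure of $\kappa_0(X)$ in $\kappa_1$.

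The extension $\kappa_1/\kappa'$ is purely inseparable, so a power of each generator lies in $A\otimes_S\kappa'$. Hence the prime $\mathfrak n_0=\mathfrak y\cap(A\otimes_S\kappa')$ satisfies
$$\sqrt{\mathfrak n_0(A\otimes_S\kappa)}=\mathfrak y. \tag{4}$$
In particular $(A\otimes_S\kappa')/\mathfrak n_0$ is finite over $\kappa'$, and $\mathfrak n_0$ is maximal.

**Step 2: lifting this field.** Write $\kappa'=\kappa_0(X)[\theta]$. Lift the minimal polynomial of $\theta$ to a monic polynomial $F\in S(X)[Y]$. Let $T$ be the completion of the local ring $S(X)[Y]/(F)$, which is finite étale over $S(X)$. By excellence, $T$ is normal, and hence **a domain**. It is flat over $S$, with maximal ideal $\mathfrak mT$ and residue field $\kappa'$.

Lifting the $X_i$ to $\Lambda$ gives a map $S(X)\to\Lambda$. Every element of the maximal ideal of $\Lambda_n$ is nilpotent, so the simple root $\theta$ lifts uniquely to a root of $F$ in $\Lambda_n$. The ideal $\mathfrak m\Lambda_n$ is finitely generated, hence nilpotent. We thus obtain compatible $S$-algebra maps $T\to\Lambda_n$ inducing the inclusion $\kappa'\subseteq\kappa$.

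**Step 3: Chevalley's lemma.** Put $A_T=A\otimes_ST$, and let $\mathfrak n\subset A_T$ be the preimage of $\mathfrak n_0$. Let $K$ be the fraction field of $S$. The module $A$ embeds in a $K$-vector space, so $A_T$ embeds in a direct sum of copies of $K\otimes_ST$. Thus $A_T$ is torsion-free over the domain $T$, and $T\to(A_T)_\mathfrak n$ is injective.

By Krull's intersection theorem, the ideals $H_j=\ker(T\to A_T/\mathfrak n^j)$ have zero intersection. Fix $u\ge1$. Since $T$ is complete, Chevalley's lemma gives $j$ with $H_j\subseteq\mathfrak m^uT$. With $C=A_T/\mathfrak n^j$, we have an exact sequence of $T$-modules of finite length
$$0\to T/H_j\to C\to E\to0.$$
It induces exact sequences, compatible as $n$ varies,
$$\operatorname{Tor}^T_1(E,\Lambda_n)\to\Lambda_n/H_j\Lambda_n\to C\otimes_T\Lambda_n. \tag{5}$$

**Step 4: descent.** The ring $C\otimes_T\Lambda_n$ is a quotient of $A\otimes_S\Lambda$. By (4), its only prime is the one corresponding to $\mathfrak y$. As $\mathfrak b$ is finitely generated, its image there is nilpotent. Hence $f$ maps to zero in $C\otimes_T\Lambda_n$ for every $n$.

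Flatness of $T$ and $\Lambda$ over $S$ gives
$$\operatorname{Tor}^T_1(\kappa',\Lambda_n)=\operatorname{Tor}^S_1(\kappa_0,\Lambda_n)=\frac{\mathfrak a^n\cap\mathfrak m\Lambda}{\mathfrak m\mathfrak a^n}.$$
By (3), this inverse system is pro-zero: each term receives the zero map from some later term. By induction on the length of $E$, the system $\operatorname{Tor}_1^T(E,\Lambda_n)$ is also pro-zero.

Use (5) at a sufficiently large index and map down to the index $n$. It follows that $f$ vanishes in $\Lambda_n/H_j\Lambda_n$. Thus $f\in\mathfrak a^n+\mathfrak m^u\Lambda$ for all $n$ and $u$. Choosing $u$ with $\mathfrak m^u\Lambda\subseteq\mathfrak a^n$ gives $f\in\mathfrak a^n$. ∎

## 6. The compactness argument

**Proposition 5.** *Let $R$ be a good normal domain all of whose residue fields are infinite. For every $k\ge1$ there is $m\ge1$ such that*
$$I^m:J\subseteq\overline{(I:J)^k}\qquad\text{for all ideals }I,J.$$

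*Proof.* Let $d=\max(1,\dim R)$, and let $b$ be as in (E1). Suppose the statement fails for some $k$. For each $i\ge1$ choose $I_i,J_i,f_i$ such that
$$f_iJ_i\subseteq I_i^{\,i},\qquad f_i\notin\overline{L_i^k},\qquad\text{where }L_i=I_i:J_i.$$
We have $L_i\ne0$, since otherwise $I_i=0$, $J_i\ne0$ and $f_i=0$. By the valuative criterion for integral closure and rescaling, there are real valuations $v_i$ of the fraction field, nonnegative on $R$, with
$$v_i(L_i)=1,\qquad v_i(f_i)<k.$$
Let $\mathfrak p_i$ be the centre of $v_i$, and put $R_i=R_{\mathfrak p_i}$.

**Step 1: the limit ring.** Fix a nonprincipal ultrafilter $\mathcal U$ on the positive integers. "For almost all $i$" will mean for all $i$ in some member of $\mathcal U$. Let $R^*=\prod_{\mathcal U}R_i$ be the ultraproduct. It is a domain containing $R$. For each finite $R$-module $M$, a finite presentation shows that
$$M\otimes_RR^*=\prod\nolimits_{\mathcal U}(M\otimes_RR_i). \tag{6}$$
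In particular $R^*$ is flat over $R$.

Define $v:R^*\to[0,\infty]$ by $v((x_i))=\lim_{\mathcal U}v_i(x_i)$. Then $v(xy)=v(x)+v(y)$ and $v(x+y)\ge\min(v(x),v(y))$. So $\mathfrak P=\{x:v(x)>0\}$ is a prime ideal. Put
$$\Lambda=R^*_\mathfrak P,\qquad\mathfrak M=\mathfrak P\Lambda,\qquad Q=\mathfrak P\cap R.$$
The map $R_Q\to\Lambda$ is flat and local, and $v$ extends to $\Lambda$. The element $f=(f_i)$ satisfies
$$v(f)\le k. \tag{7}$$

Choose $d$ generators of a reduction $\mathfrak a_i$ of the ideal $\{x\in R_i:v_i(x)\ge1\}$. They define $d$ elements of $R^*$, which generate an ideal $\mathfrak a\subseteq\Lambda$ with $v(\mathfrak a)\ge1$.

If $x=(x_i)\in\mathfrak P$, there is a fixed $s$ such that $x_i^s\in\overline{\mathfrak a_i}$ for almost all $i$. Then $x_i^{s(b+1)}\in\mathfrak a_i$ by (E1). Therefore $\sqrt{\mathfrak a}=\mathfrak M$.

By (E1) for the fixed ideal $Q$, there is $\ell$ with $\mathfrak a_i^{n+\ell}\cap QR_i\subseteq Q\mathfrak a_i^n$ for all $i$ and $n$. For fixed $n$, the ideal $Q\mathfrak a_i^n$ has a list of generators of length independent of $i$. So the inclusion passes to $R^*$, and then to its localization:
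$$\mathfrak a^{n+\ell}\cap Q\Lambda\subseteq Q\mathfrak a^n.$$
Thus $R_Q\to\Lambda$ and $\mathfrak a$ satisfy the hypotheses of Proposition 4.

**Step 2: choice of a denominator.** Let $I^*=\prod_{\mathcal U}I_i^{b+1}R_i$, an ideal of $R^*$. Choose $w_{i1},\dots,w_{id}\in J_i$ generating a reduction of $J_iR_i$. We claim that at least one of the $d$ elements $(w_{i\mu})_i\in R^*$ is not integral over $I^*\Lambda$.

Otherwise there is $\sigma=(\sigma_i)\notin\mathfrak P$ whose product with each of them is integral over $I^*$. The $d$ equations of integral dependence then hold for almost all $i$. For those $i$,
$$\sigma_iJ_iR_i\subseteq\overline{I_i^{b+1}R_i}\subseteq I_iR_i.$$
Hence $\sigma_i\in L_iR_i$ and $v(\sigma)\ge1$, a contradiction.

Fix an element $w=(w_i)$, with $w_i\in J_i$, that is not integral over $I^*\Lambda$. In particular $w\ne0$.

**Step 3: choice of a regular chart.** Inside the fraction field of $\Lambda$, let $\Lambda'=\Lambda[I^*/w]$, and let $\mathfrak e$ be its ideal generated by $I^*/w$. This ideal is proper, since an expression of $1$ as an element of $\mathfrak e$ would give an equation of integral dependence for $w$. Now $\Lambda'/\mathfrak e$ is a nonzero quotient of the local ring $\Lambda$. So $\mathfrak e+\mathfrak M\Lambda'$ is a maximal ideal.

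Dominate the localization at this ideal by a valuation ring, and apply (E3). We obtain a valuation ring $(W,\mathfrak m_W)$ containing $\Lambda$, a regular domain $A\supseteq R$ of finite type over $R$, and a $\Lambda$-algebra map $\psi:A\otimes_R\Lambda\to W$, such that
$$\mathfrak M\subseteq\mathfrak m_W,\qquad I^*\subseteq w\,\mathfrak m_W. \tag{8}$$

**Step 4: division and descent.** For this fixed $A$, apply Proposition 3 to each triple $(\mathfrak p_i,I_i^{b+1},w_i)$. By (6), the resulting elements of $A_{\le q}$ define elements $a_1,\dots,a_r\in A_{\le q}\otimes_RR^*$. Let $\mathfrak b$ be the ideal they generate in $A\otimes_R\Lambda$.

Write the first assertion of Proposition 3 in terms of a fixed finite generating set of $A_{\le q}$. It gives $wa_\lambda\in I^*(A\otimes_R\Lambda)$. By (8), $\psi(a_\lambda)\in\mathfrak m_W$. So $\psi$ maps both $\mathfrak b$ and $\mathfrak M$ into $\mathfrak m_W$, and together they do not generate the unit ideal.

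Fix $n$. For all $i\ge(b+1)N(n)$ we have $w_if_i\in(I_i^{b+1})^{N(n)}$, so the second assertion of Proposition 3 applies to $f_i$. The resulting identities have a fixed number of terms, and their coefficients lie in $A_{\le N(n)}\otimes_RR_i$. They hold in $A_{\le N(n)+qn}\otimes_RR_i$. By (6) they pass to the ultraproduct and give $1\otimes f\in\mathfrak b^n$.

This holds for every $n$. Proposition 4, applied to $R_Q$ and $A\otimes_RR_Q$, gives $f\in\mathfrak a^n$ for every $n$. Then $v(f)=\infty$, contradicting (7). ∎

## 7. Proof of Theorem A

### The normal case

Take $R\to R_1$ as in (E5), and put $R_2=R_1(X)$. Then $R\to R_2$ is faithfully flat with reduced fibres. The ring $R_2$ is a finite product of good normal domains with infinite residue fields. Colon ideals commute with flat extension, and every ideal of $R$ is contracted from $R_2$. So it suffices to treat the factors of $R_2$, and we may assume that $R$ satisfies the hypotheses of Proposition 5.

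Let $d=\max(1,\dim R)$. Choose $c\ne0$ with $R_c$ regular. Replacing $c$ by a power, we may assume that Proposition 2 holds with $e=1$. Let $b$ and $\ell$ be the constants of (E1) for $R$ and the ideal $cR$. Then $L^{j+\ell}:c\subseteq L^j$ for all ideals $L$ and all $j\ge0$.

Put $k=b+\ell+1$. Since $\overline{L^{kn}}\subseteq L^{(\ell+1)n}$, dividing by $c$ a total of $n$ times gives
$$\overline{L^{kn}}:c^n\subseteq L^n\qquad\text{for all }L\text{ and all }n\ge1. \tag{9}$$

Take $m$ from Proposition 5 for this $k$, and set $h=m+d$. If $f\in\overline{I^{hn}}:J^n$, Propositions 2 and 5 give
$$c^nf\in\overline{(I^m:J)^n}\subseteq\overline{(I:J)^{kn}}.$$
By (9), $f\in(I:J)^n$.

### The geometrically unibranch case

Let $R'$ be the normalization of $R$, generated as an $R$-module by $u_1,\dots,u_s$. Put
$$x=\sum_jX_ju_j\in R'[X_1,\dots,X_s],\qquad \mathfrak f=xR'[X]\cap R[X].$$
The map $\operatorname{Spec}R'[X]\to\operatorname{Spec}R[X]$ is a homeomorphism. So $x$ and $\mathfrak fR'[X]$ have the same zero set, and $x^\rho\in\mathfrak fR'[X]$ for some $\rho\ge1$. Specializing the $X_j$ to elements of $R$ gives $y^\rho\in(yR'\cap R)R'$ for all $y\in R'$. Therefore
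$$\mathfrak c^\rho\subseteq\overline{(\mathfrak c\cap R)R'}\qquad\text{for every ideal }\mathfrak c\subseteq R'.$$

Let $h'$ be a constant for $R'$, let $b$ be the constant of (E1) for $R$, and set $h=h'\rho(b+1)^2$. Given $I$ and $J$, put $\mathfrak c=I^{b+1}R':JR'$. Then
$$\mathfrak c\cap R\subseteq\overline{I^{b+1}}:J\subseteq I:J.$$
Let $f\in\overline{I^{hn}}:J^n$ and $n'=\rho(b+1)n$. Then $fJ^{n'}\subseteq\overline{(I^{b+1})^{h'n'}}$. The normal case gives
$$f\in\mathfrak c^{n'}\cap R\subseteq\overline{(I:J)^{(b+1)n}}\subseteq(I:J)^n.$$
This proves Theorem A, and with it Theorem B. ∎

## 8. Proofs of Theorems C and D

### Proof of Theorem C

For the first assertion, $P^{(hn)}\subseteq P^n\subseteq Q^{(tn)}$ by Theorem B.

For the second, take $R_2$ as in §7 and a prime $P_2$ minimal over $PR_2$. The map $R_P\to(R_2)_{P_2}$ is faithfully flat, and $P$ generates the maximal ideal of the target. So it preserves orders. We may therefore assume that we have $c,d,k,h$ as in the normal case of §7. Proposition 2, the inclusion (9) and Theorem A hold with these same constants in every $R_P$.

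Work in $R_P$, with maximal ideal $\mathfrak m$. We may assume $x,y\in\mathfrak m$. Put $n=\operatorname{ord}_Px+\operatorname{ord}_Py$, so that $x,y\notin\mathfrak m^n$. Let $v$ range over the Rees valuations of $\mathfrak m$, normalized by $v(\mathfrak m)=1$. Thus $\overline{\mathfrak m^j}$ consists of the elements of value at least $j$ for every $v$.

This set of valuations is irredundant. So for each $v$ there is $u\ne0$ with $v(u)<v'(u)$ for all $v'\ne v$. Choose $j$ such that $j(v'(u)-v(u))\ge v(x)/n$ for these $v'$, and choose $\pi\in\mathfrak m$ with $v(\pi)=1$. Fix a sufficiently large integer $M>d$, the same for all $v$. For a suitable $r\ge0$, the element $w_v=u^j\pi^r$ satisfies
$$M\le v(w_v)+v(x)/n<M+1,\qquad v'(w_v)\ge M\quad(v'\ne v).$$

Let $J$ be the ideal generated by the $w_v$. Then $xJ^n\subseteq\overline{\mathfrak m^{Mn}}$. Proposition 2 gives $c^nx\in\overline{L^n}$, where $L=\mathfrak m^{M-d}:J$. Since $x\notin\mathfrak m^n$, it follows from (9) that there is $z\in L\setminus\mathfrak m^k$. For every $v$,
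$$v(z)\ge M-d-v(w_v)>v(x)/n-d-1.$$

Suppose $xy\in\mathfrak m^{Cn}$ with $C=hk+d+1$. Then $z^ny\in\overline{\mathfrak m^{khn}}$. Theorem A gives $y\in(\mathfrak m^k:z)^n\subseteq\mathfrak m^n$, a contradiction. Hence $\operatorname{ord}_P(xy)<Cn$. ∎

### Proof of Theorem D

**Part 1.** Let $R'$ be the normalization. Suppose the normalization map is bijective on closed points. Then the diagonal of $\operatorname{Spec}(R'\otimes_RR')$ is closed and contains every closed point, so it is the whole space. The normalization is therefore a universal homeomorphism, and Theorem B applies.

The converse is an instance of the known obstruction to equivalence of the two topologies [Sc]. Here is a direct proof. Suppose two distinct maximal ideals $\mathfrak m_1,\mathfrak m_2$ of $R'$ lie over the same maximal ideal of $R$. Choose $c\ne0$ with $cR'\subseteq R$. Since $\operatorname{ht}\mathfrak m_1\ge2$, there is a nonzero $y\in\mathfrak m_1$ lying neither in $\mathfrak m_2$ nor in any minimal prime of $cR'$.

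Let $P'\subseteq\mathfrak m_1$ be a minimal prime of $yR'$, and put $P=P'\cap R$. Then $c\notin P'$, so $R_P=R'_{P'}$ and $cy^n\in P^{(n)}$ for all $n$. Also $P\subseteq\mathfrak m_2$. If every $P^j$ contained a symbolic power of $P$, we would get $c\in\bigcap_j\mathfrak m_2^jR'_{\mathfrak m_2}=0$. So the topologies of $P$ differ.

**Part 2.** Let $K$ be a field, $S=K[[x,y]]$, and
$$R=K[[x+y]]+xyS.$$
This ring is finite over $K[[x+y,xy]]$, so it is a complete local domain of dimension two. Let $\mathfrak m$ be its maximal ideal. For a prime $P$ of height one, primary decomposition gives $P^j\supseteq P^{(j)}\cap\mathfrak m^s$ for some $s$. Chevalley's lemma gives $P^{(n)}\subseteq\mathfrak m^s$ for large $n$. So the two topologies agree for every prime.

Given $n$, choose $N>n+1$ and put $P=(y-x^N)S\cap R$. Since $xyS\subseteq R$ and $xy\notin P$, we have $R_P=S_{(y-x^N)}$. Hence
$$f=xy\,(y-x^N)^n\in P^{(n)}.$$
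If $\phi(x+y)+xyg\in P$, setting $y=0$ shows that $x^N$ divides $\phi(x)$. Thus $P\subseteq((x+y)^N,xy)S$.

Let $v$ be the monomial valuation with $v(x)=N$ and $v(y)=1$. Then $v(P^2)\ge2N$, whereas $v(f)=N+1+n<2N$. Therefore $P^{(n)}\not\subseteq P^2$. ∎
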